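# Additive Classes, Base Change and Higher Torsions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The higher Cheeger–Müller/Bismut–Zhang problem asks for a topological formula for the Bismut–Lott analytic torsion form. Puchol and Yan obtained a relative formula for unitarily flat bundles, assuming Thom–Smale transversality for a fiberwise generalized Morse function. We prove a formula for every fibration with closed fibers and every flat complex vector bundle. Modulo exact forms, the analytic torsion form is the smooth Dwyer–Weiss–Williams torsion form plus an explicit characteristic class of the vertical tangent bundle. The main step is a uniqueness theorem for additive characteristic classes with no hypothesis on monodromy. We also compute the defect in the transfer index conjecture of Bunke and Gepner. It vanishes for odd-dimensional fibers and is always killed by 4, but it can be nonzero.

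## 1. Introduction

### 1.1. Overview

Cheeger [Ch] and Müller [Mü] identified Ray–Singer torsion with Reidemeister torsion, and Bismut and Zhang [BZ] extended the comparison to arbitrary flat bundles. For families, the analytic invariant is the torsion form of Bismut and Lott [BL]. There are two topological invariants. Igusa–Klein torsion [Ig1] comes from parametrized Morse theory, and the smooth torsion of Dwyer, Weiss and Williams [DWW] comes from an index theorem in algebraic K-theory.

One line of work on the comparison uses Witten deformation. Bismut and Goette [BGo] treated fiberwise Morse functions satisfying Thom–Smale transversality, and Goette [Go1] dropped transversality while keeping the Morse function. Puchol and Yan [PY] allowed birth-death points. They assume transversality and unitary holonomy, and they compute the difference between the torsions of a flat bundle and of a trivial one. A general comparison with Igusa–Klein torsion was announced in [Go2], but to our knowledge its proof has not appeared. Mickler's recent theorem [Mi] for flat superconnections concerns a single manifold.

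A second line of work is axiomatic. Igusa [Ig2] classified higher torsion invariants with trivial coefficients on fibrations with unipotent monodromy. Smooth torsion satisfies his axioms by [BDKW]. Puchol, Zhang and Zhu [PZZ2] verified them for analytic torsion, using their gluing formula [PZZ1] and Ma's theorem [Ma], and so obtained the comparison for trivial coefficients. Ohrt [Oh1] extended the classification to finite holonomy, under restrictions on the base and the fiber.

We follow the second line and remove all conditions on the fibration and on the flat bundle.

### 1.2. Basic settings

Let $\pi:M\to S$ be a smooth fibration with closed fiber $Z$, and let $F\to M$ be a flat complex vector bundle of rank $m$. Let $H=H^\bullet(Z,F)$, with its Gauss–Manin connection. Choose a Euclidean connection $\nabla$ on $TZ$ and arbitrary Hermitian metrics $h^F$ and $h^H$. We write $h(F)$ for the closed odd form $h(\nabla^F,h^F)$ of [BL], and we put $h(H)=\sum_i(-1)^ih(H^i)$.

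Let $\widetilde{\mathcal T}(M,F)$ be the modified analytic torsion form. It is the Bismut–Lott form plus the transgressions that replace the $L^2$ metric by $h^H$ and the Bismut connection by $\nabla$. It satisfies
$$d\widetilde{\mathcal T}(M,F)=\int_Z e(TZ,\nabla)\,h(F)-h(H).\tag{1.1}$$

The smooth index theorem gives a homotopy in the algebraic K-theory of $\mathbb C$ between the class of $H$ and the Becker–Gottlieb transfer of the class of $F$. We use the homotopy constructed by Raptis and Steimle [RS]. The Borel regulator turns it into a second solution $\mathcal T^{\rm top}(M,F)$ of (1.1), which we call the *smooth Dwyer–Weiss–Williams torsion form* (Definition 3.2).

For a real vector bundle $\xi$, let $J(\xi)$ be the additive class of [BGo], in the normalization of [BL]:
$$J(\xi)=\frac12\sum_{k\ge1}\frac{(4k+1)!}{2^{4k}((2k)!)^2}\,\zeta'(-2k)\,\mathrm{ch}(\xi\otimes\mathbb C)^{[4k]}.$$

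### 1.3. Main results

**Theorem 1.1.** *For every smooth fibration with closed fibers and every flat complex vector bundle $F$ of rank $m$,*
$$\widetilde{\mathcal T}(M,F)=\mathcal T^{\rm top}(M,F)+m\int_Z e(TZ)\,J(TZ)\qquad\text{in }\Omega^\bullet(S)/d\Omega^\bullet(S).$$
*In particular,*
$$\widetilde{\mathcal T}(M,F)-\widetilde{\mathcal T}(M,\mathbb C^m)=\mathcal T^{\rm top}(M,F)-\mathcal T^{\rm top}(M,\mathbb C^m).\tag{1.2}$$

**Remark 1.2.** The positive degree part of the left side of (1.2) is the quantity computed in [PY]. So under their hypotheses the right side agrees in positive degree with their combinatorial torsion, and (1.2) extends their formula to all $(M,F)$. Those hypotheses are restrictive. They make the metric and the differential of the Thom–Smale complex parallel, which forces the relative torsion class to vanish. It does not vanish for the circle bundles of [BL, §4].

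We do not prove that $\mathcal T^{\rm top}$ equals Igusa–Klein torsion. That is a purely topological question, studied in [BDKW] for trivial coefficients and in [Oh2] for finite holonomy.

To state the uniqueness theorem, let $X$ be a space. A *family over $X$* is a smooth bundle $M\to S$ of compact manifolds, possibly with boundary, together with a map $f:M\to X$.

**Definition 1.3.** An *additive class* of degree $k$ assigns $\Delta(M)=\Delta(M,f)\in H^k(S;\mathbb R)$ to each family over $X$, subject to the following conditions.

1. It is natural under pullback, and $\Delta(\emptyset)=0$.
2. If a fiberwise neat hypersurface $N$ cuts $M$ into $M_1$ and $M_2$, then $\Delta(M)=\Delta(M_1)+\Delta(M_2)-\Delta(N)$.
3. For every vector bundle $\xi$ on $M$, the disc bundle satisfies $\Delta(\mathbb D(\xi))=\Delta(M)$.

The Becker–Gottlieb transfer gives an additive class $\mathrm{tr}^*f^*x$ for each $x\in H^k(X;\mathbb R)$; see [BS], where similar axioms are studied.

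**Theorem 1.4.** *Every additive class equals $\mathrm{tr}^*f^*x$ for a unique $x\in H^k(X;\mathbb R)$. In particular, it is zero if it vanishes on families whose fiber is a point.*

Finally, let $\mathcal O$ be a number ring and $\mathcal V$ a local system of finitely generated $\mathcal O$-modules on $M$, with metrics on its complexifications. Bunke and Gepner define topological and analytic indices in the differential K-theory $\widehat{K\mathcal O}{}^0(S)$ and conjecture that they agree [BGe, Conjecture 5.3]. Let $a$ be the structure map from even forms to this group.

**Theorem 1.5.** *We have*
$$\widehat{\mathrm{ind}}{}^{\rm an}(\mathcal V)-\widehat{\mathrm{ind}}{}^{\rm top}(\mathcal V)=a\big(\mathrm{rk}(\mathcal V)\,\mathrm{tr}^*J(TZ)\big).$$
*This element is killed by $4$, and it vanishes when $\dim Z$ is odd. It is nonzero for $\mathcal V=\mathcal O=\mathbb Z$ on a certain $\mathbb{RP}^2$-bundle over $S^2\times S^2$.*

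### 1.4. Main ideas and difficulties

The two torsion forms are not closed, but their difference is. After subtracting the $J$ term, it becomes an additive class defined on all families. It is essential that no family is excluded: higher torsion itself is additive on unipotent families, and it is not a transfer class.

To prove Theorem 1.4 we kill the fiberwise homology one degree at a time, as in [Wa2, §1.7] and [Ig2]. The difficulty is that generators of a homology group cannot be chosen globally on $S$. We show that a suitable local system of generators exists after a base change that is injective on real cohomology. This reduces the problem to families with cells in a single dimension. Waldhausen determined the stable homology of their classifying space, and a dimension count finishes the proof.

### 1.5. Organization of the paper

Part I (§§2–4) defines $\mathcal T^{\rm top}$ and deduces Theorem 1.1 from Theorem 1.4 and two intermediate results. Part II (§§5–7) proves Theorem 1.4 and is independent of Part I. Part III (§§8–10) proves the intermediate results and Theorem 1.5.

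### 1.6. Notations and conventions

Identities between torsion forms hold modulo exact forms. Exactness can be tested on compact submanifolds, so bases are compact, possibly with boundary. By thickening, a natural class is also defined over finite complexes, and hence over any space carrying a family. Naturality over $S\times[0,1]$ gives invariance under homotopies of $f$.

We put $I=[0,1]$. Corners are rounded, $\partial M$ is the fiberwise boundary, and $DM=\partial(M\times I)$ is the fiberwise double. The disc and sphere bundles of $\xi$ are $\mathbb D(\xi)$ and $\mathbb S(\xi)$. Paths are taken up to homotopy with fixed ends.

# Part I. Topological torsion and the comparison formula

## 2. Preliminaries

### 2.1. The regulator and finite-dimensional torsion

Let $\mathbf H=\prod_{j\ge0}\Sigma^{2j+1}H\mathbb R$. We model $\Omega^\infty\mathbf H$ by the simplicial abelian group of closed odd forms on simplices. A closed odd form on $S$ is then a point of $\mathrm{Map}(S,\Omega^\infty\mathbf H)$. By de Rham's theorem, a path from $\alpha$ to $\alpha'$ is the same as a form $\eta$, modulo exact forms, with $d\eta=\alpha'-\alpha$.

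Flat bundles with Hermitian metrics on simplices form a simplicial symmetric monoidal groupoid. Metrics form convex sets, so its realization is $\coprod_mBGL_m(\mathbb C)$, where the groups are discrete. The form $h$ is additive under orthogonal sums. As in [BGe], group completion gives a map of spectra $r:K(\mathbb C)\to\mathbf H$ and natural paths
$$r[F]\simeq h(F).\tag{2.1}$$
Let $C$ be a local system of perfect complexes, in the homotopy coherent sense, with metrics on its cohomology. Its Postnikov filtration gives a path $[C]\simeq\sum(-1)^i[H^i(C)]$, and hence a path
$$r[C]\simeq h(H(C)).\tag{2.2}$$

**Lemma 2.1.** *Let $C'\to C\to C''$ be a cofiber sequence of such local systems. Under (2.2), the additivity path $[C]\simeq[C']+[C'']$ corresponds to the Bismut–Lott torsion form of the long exact sequence, with the sign that makes their differentials agree.*

*Proof.* The difference of the two forms is closed and natural, so its class is independent of the metrics. It therefore comes from $H^*(BG;\mathbb R)$, where $G$ is the monoid of self-equivalences of a map of perfect complexes.

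Such a map is a direct sum of copies of the objects
$$E_0=(0\to\mathbb C),\quad E_1=(\mathbb C\xrightarrow{=}\mathbb C),\quad E_2=(\mathbb C\to0),\quad E_{a+3}=E_a[1]\quad(a\in\mathbb Z).$$
The group $\mathrm{Hom}(E_a,E_b)$ is $\mathbb C$ if $b-a\in\{0,1\}$, and is zero otherwise. Let $G_0$ be the product of the discrete general linear groups of the multiplicity spaces. Then $BG_0\to BG$ is a section of a fibration $BG\to BG_0$. Its fiber $W$ is built in finitely many principal stages from Eilenberg–MacLane spaces, whose groups consist of maps from an $E_a$-summand to an $E_b$-summand with $b>a$.

We use the standard "center kills" argument. Let $z\in G_0$ act by $2^a$ on the $E_a$-summand. It acts on the groups above by $2^{b-a}$. So each $\widetilde H_i(W;\mathbb Q)$ is annihilated by a product of factors $z-2^j$ with $j>0$, and $z-1$ acts invertibly on $H_*(G_0;\widetilde H_i(W;\mathbb Q))$. It also acts by zero, since $z$ is central. Hence $BG_0\to BG$ is a rational homology isomorphism.

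Over $BG_0$, the sequence is a sum of shifts and rotations of sequences $V\xrightarrow{=}V\to0$, with $V$ a flat bundle. For matching metrics both forms vanish. ∎

### 2.2. Review of analytic torsion forms

We use three known results. Cohomology bundles of pieces with boundary are taken with absolute boundary conditions.

**Theorem 2.2.**

(a) *([PZZ1]; another proof is in [Ya].) Let $M=A\cup_NB$ have closed fibers, with all geometric data of product form near $N$. Let $\mathcal T_{\rm MV}$ be the torsion form of the Mayer–Vietoris sequence. Then*
$$\widetilde{\mathcal T}(M)+\widetilde{\mathcal T}(N\times I)-\widetilde{\mathcal T}(A)-\widetilde{\mathcal T}(B)+\mathcal T_{\rm MV}=0.\tag{2.3}$$

(b) *([Bu], [BGo], with the product formula of [BL]; in degree zero, [Ch], [Mü].) Let $\xi\to S$ have rank $\rho\ge2$, and let $(F,h^F)$ be pulled back from $S$. Give the fiberwise cohomology $F\oplus(F\otimes o(\xi))[1-\rho]$ of $\mathbb S(\xi)$ the metric induced by $h^F$. Then*
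$$\widetilde{\mathcal T}(\mathbb S(\xi),F)=(1+(-1)^\rho)\,m\,J(\xi).$$

(c) *([Ma].) Let $M'\to M\to S$ be fibrations with closed fibers, and use a direct sum connection on the vertical tangent bundle of $M'\to S$. Suppose that the fiberwise Leray spectral sequence degenerates at $E_2$ and has at most one nonzero term in each total degree. Then, for corresponding metrics on cohomology,*
$$\widetilde{\mathcal T}(M'/S,F)=\int_Ze(TZ,\nabla)\,\widetilde{\mathcal T}(M'/M,F)+\sum_i(-1)^i\,\widetilde{\mathcal T}\big(M/S,H^i(M'/M,F)\big).$$

## 3. Topological Torsion Forms

### 3.1. The transfer on forms

In this section fibers may have boundary. A *vector field* is a smooth section $v$ of the radial compactification of $TZ$ that is infinite and points outward along $\partial M$. Such sections form a contractible space.

Embed $M$ fiberwise in $S\times\mathbb R^L$, and identify the normal bundle $\nu$ with a tubular neighborhood. Over the locus where $v$ is finite, the map
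$$\nu\longrightarrow\mathbb R^L\times M,\qquad(x,y)\longmapsto(v(x)+y,\,x)\tag{3.1}$$
is proper. Its extension by $\infty$ is the Becker–Gottlieb transfer $S^L\wedge S_+\to S^L\wedge M_+$.

Let $U$ be the Mathai–Quillen Thom form of $(TZ,\nabla)$, and put $e_v=v^*U$. Let $U_\nu$ be a Thom form of $\nu$. Then $U\wedge U_\nu$ is a Thom form on $\mathbb R^L\times M$. Its difference from the standard one has a rapidly decreasing primitive, which is unique up to exact forms by the Thom isomorphism.

Multiply this primitive by a closed form $\alpha$ on $M$, pull back by (3.1), and integrate over $\mathbb R^L$. This gives a natural path
$$\mathrm{tr}^*\alpha\simeq\int_Ze_v\wedge\alpha.\tag{3.2}$$
For closed fibers we take $v=0$ unless stated otherwise, so that $e_v=e(TZ,\nabla)$.

### 3.2. The index path

Consider the cobordism category whose objects are compact $(n-1)$-manifolds with boundary and whose morphisms are cobordisms between them, all with maps to $X$. The loop space of its classifying space is the zeroth space of a connective spectrum $\mathbf C_n(X)$. A family over $X$ with $n$-dimensional fibers is a family of endomorphisms of $\emptyset$. It therefore defines $[M]:S\to\Omega^\infty\mathbf C_n(X)$.

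**Theorem 3.1** (Genauer [Ge]; see [RS, §§3–4]). *Linear disc bundles induce an equivalence $\Sigma^\infty(BO(n)\times X)_+\to\mathbf C_n(X)$.*

There are two maps of spectra [RS, §§4–5]:
$$\chi:\mathbf C_n(X)\to\mathbf A(X),\qquad t:\mathbf C_n(X)\to\Sigma^\infty X_+ .$$
Here $\mathbf A(X)$ is Waldhausen's K-theory of retractive spaces. The map $\chi$ sends a cobordism $W$ with incoming end $\partial_0W$ to $W\cup_{\partial_0W}X$, and it sends compositions to cofiber sequences. The map $t$ applies (3.1), with $v$ infinite and pointing in the direction of time along both ends. It sends compositions to sums.

Let $\iota:\Sigma^\infty X_+\to\mathbf A(X)$ be the unit. On linear disc bundles, both $\chi$ and $\iota t$ are identified with $\iota$ applied to the center. For $\chi$ we use the projection to the center, and for $t$ the radial vector field. By Theorem 3.1, this identification extends to a homotopy of spectrum maps
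$$\chi\simeq\iota t,\tag{3.3}$$
and the extension is unique up to homotopy. This is the smooth index theorem in the form of [RS].

A flat bundle $F$ on $X$ gives an exact contravariant functor $Y\mapsto C^\bullet(Y,X;F)$, and so a map $\mathbf A(X)\to K(\mathbb C)$. Applying it to (3.3) gives the *index path*
$$[C^\bullet(Z,F)]\simeq\mathrm{tr}^*[F].\tag{3.4}$$
The construction is natural in $X$, and one may take $X=M$.

**Definition 3.2.** The form $\mathcal T^{\rm top}(M,F)$ is the one corresponding to the path
$$h(H)\simeq r[C^\bullet(Z,F)]\simeq\mathrm{tr}^*r[F]\simeq\mathrm{tr}^*h(F)\simeq\int_Ze_v\wedge h(F)$$
obtained from (2.2), (3.4), (2.1) and (3.2).

This form is natural in $S$, and for closed fibers it satisfies (1.1).

## 4. Intermediate Results

For families with closed fibers, put
$$\delta(M)=\widetilde{\mathcal T}(M,F)-\mathcal T^{\rm top}(M,F)-m\int_Ze(TZ)J(TZ).$$
This form is closed by (1.1). It is natural, so its class in $H^{\rm even}(S;\mathbb R)$ is independent of the geometric data. It is additive under disjoint unions. It vanishes when the fiber is a point, since for $h^H=h^F$ all three terms are then zero.

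**Proposition 4.1.** *If $M=A\cup_NB$, then*
$$2\delta(M)=\delta(DA)+\delta(DB).\tag{4.1}$$
*If $\xi\to M$ has rank at least $\dim Z+2$, then*
$$\delta(\mathbb S(\xi))+\delta(\mathbb S(\xi\oplus\mathbb R))=2\delta(M).\tag{4.2}$$
*In both formulas the flat bundles are pulled back from $M$.*

**Proposition 4.2.** *Each homogeneous component of*
$$\Delta(M)=\tfrac12\delta(DM)+\tfrac12\delta(\partial M)$$
*is an additive class of families over $BGL_m(\mathbb C)$.*

*Proof of Theorem 1.1.* For closed fibers, $DM=M\sqcup M$, so $\Delta=\delta$. In particular $\Delta$ vanishes when the fiber is a point. By Proposition 4.2 and Theorem 1.4, $\Delta=0$. Hence $\delta=0$. ∎

# Part II. Additive characteristic classes

## 5. Families of Partitions

Let $\Delta$ be an additive class of degree $k$. Its values on families with fiber a point define a class $x\in H^k(X;\mathbb R)$. After subtracting $\mathrm{tr}^*f^*x$, we may assume that these values are zero. We must show that $\Delta=0$.

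It suffices to treat families with connected total space. Replacing $X$ by a thickening of that total space, we assume throughout Part II that $X$ is a compact connected submanifold of codimension zero in a Euclidean space.

### 5.1. Products and pushouts

**Lemma 5.1.** *$\Delta(S\times Z,f)=0$ for every $Z$ and $f$.*

*Proof.* If $Z$ is a disc, then $f$ is homotopic to a map factoring through $S$, and condition 3 applies. In general, take a handle decomposition of $Z$. The attaching regions have smaller dimension, so the claim follows from condition 2 and induction on $\dim Z$. ∎

This settles $k=0$, so we assume $k>0$. Let $Y\to S$ be a fibration with a map to $X$. A *model* of $Y$ is a family $M$ with a fiber homotopy equivalence $M\to Y$. We call $Y$ *smoothable* if it has a model.

**Lemma 5.2.** *Let $A\leftarrow B\to C$ be fiberwise maps of families, compatible with the maps to $X$ up to given homotopies. The fiberwise homotopy pushout has a model $M$ with*
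$$\Delta(M)=\Delta(A)+\Delta(C)-\Delta(B).$$

*Proof.* Replace $A$ and $C$ by the disc bundles of vertical normal bundles. They are then vertically parallelizable, with a common fiber dimension that is as large as we wish.

By general position, the two maps from $B$ are fiberwise homotopic to embeddings into the interiors. Their normal bundles are stably isomorphic and have rank greater than $\dim B$, so both are isomorphic to one bundle $\nu$. Glue $\mathbb D(\nu)\times I$ to $A\times I$ and $C\times I$ along the tubular neighborhoods in $A\times1$ and $C\times1$. Conditions 2 and 3 give the formula. ∎

### 5.2. Waldhausen's theorem

A *retractive fibration* is a fibration $Y\to S$ with fiberwise maps $S\times X\to Y\to S\times X$ whose composite is the identity. We write $\Sigma_XY$ for its suspension over and under $X$. Put $R=\Sigma^\infty(\Omega X)_+$. Spectra parametrized over $X$ are the same as $R$-modules, so $\Sigma^\infty_XY$ is a local system of $R$-modules on $S$.

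We call $Y$ *pure* if its fibers are equivalent, as retractive spaces, to $X\vee\bigvee_gS^p$ for some $g\ge0$ and $p\ge2$. In that case $\Sigma_X^{\infty-p}Y$ has fiber $R^g$.

Put $X_n=X\times I^n$. A *partition* is a compact codimension zero submanifold $P\subset X_n\times I$ that contains a neighborhood of $X_n\times0$, misses $X_n\times1$, and has horizontal frontier near $\partial X_n\times I$. The *standard partition* is a bottom slab with $g$ trivial $p$-handles attached. Let $\mathcal P^p_g(X_n)$ be the space of partitions joined to the standard one by isotopies and by inclusions whose difference is an $h$-cobordism between the frontiers.

There are three stabilization maps.

* The first adds a trivial handle.
* The second raises $n$. It takes the union of $P\times I'$ with a bottom slab, where $I'$ is a smaller interval inside $I$.
* The third raises $n$ and $p$. It glues a constant thick slab to each of the two sides $P\times\partial I'$ of $P\times I'$.

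Let $\mathcal P(X)$ be the homotopy colimit over $g$, $p$ and $n$.

**Theorem 5.3** (Waldhausen [Wa1, Theorem 1 and §5], [Wa3]; see also [WJR]).

(a) *The plus construction $\mathcal P(X)^+$ is equivalent to a component $Q_0(X_+)$ of $\Omega^\infty\Sigma^\infty X_+$.*

(b) *The map $\mathcal P(X)\to BGL(R)$ given by $P\mapsto\Sigma_X^{\infty-p}P$ is the homotopy pullback of $\mathcal P(X)^+\to BGL(R)^+$. In particular, a map to $BGL(R)$ that becomes null-homotopic in $BGL(R)^+$ lifts to $\mathcal P(X)$.*

### 5.3. Vanishing on pure fibrations

**Lemma 5.4.** *$\Delta$ vanishes on every family of partitions in $\mathcal P^p_g(X_n)$.*

*Proof.* An additive class of positive degree vanishes on constant families. So the first two stabilizations preserve it, and the third multiplies it by $1-2=-1$. After multiplication by $(-1)^p$, it therefore defines a cohomology class of $\mathcal P(X)$. Let $\widehat\Delta$ be the class obtained from $\Delta$. For $x\in H^{>0}(X;\mathbb R)$, let $\widehat x$ be the class obtained from $\mathrm{tr}^*f^*x$.

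Fix $g\ge k$ and distinct interior points $y_1,\dots,y_g\in I^n$. Attach small trivial handles at the points $(x_i,y_i)$, where each $x_i$ ranges over a slightly shrunken copy of $X$. This defines a map $\kappa:X^g\to\mathcal P(X)$. The slab, the handles and the attaching regions are product bundles. Lemma 5.1 and additivity give
$$\kappa^*\widehat\Delta=0,\qquad\kappa^*\widehat x=\sum_{i=1}^g\mathrm{pr}_i^*x.$$

Let $\Lambda$ be the free graded commutative algebra on $H^{>0}(X;\mathbb R)$. The composite
$$\Lambda\longrightarrow H^*(\mathcal P(X);\mathbb R)\xrightarrow{\ \kappa^*\ }H^*(X;\mathbb R)^{\otimes g}$$
is injective in degrees at most $g$. Indeed, for $l\le g$, the component of a word of length $l$ in $(H^{>0})^{\otimes l}\otimes1^{\otimes(g-l)}$ is its graded symmetrization, and shorter words have no such component.

By Theorem 5.3(a), $H^k(\mathcal P(X);\mathbb R)$ has the same finite dimension as the degree $k$ part of $\Lambda$. Hence $\kappa^*$ is injective in degree $k$, and $\widehat\Delta=0$. ∎

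**Proposition 5.5.** *$\Delta(M)=0$ for every model $M$ of a pure retractive fibration.*

*Proof.* We have $f:M\to X$, a fiberwise map $i:S\times X\to M$, and a homotopy from $fi$ to the projection. For large $n$, deform $f$ to a fiberwise embedding into the interior of $X_n\times I$, above a bottom slab $B$. Let $M_1$ be a closed tubular neighborhood of the image.

The map $i$ and the homotopy give a fiberwise map of $X\times I$ into $X_n\times I$, with one end in $B$ and the other in $M_1$. By general position, we may take it to be an embedding that meets $B\cup M_1$ only at its ends. Let $P$ be the union of $B$, $M_1$ and a tubular neighborhood of this cylinder.

Then $P$ is a family of partitions that thickens the mapping cylinder of $i$. The added pieces and the gluing regions are disc bundles over product bundles. Hence $\Delta(P)=\Delta(M)$.

It remains to see that each fiber $P_s$ lies in $\mathcal P^p_g(X_n)$. Represent the $g$ spheres by disjoint handles in $P_s$, trivially attached to $B$. By general position they form a partition isotopic to the standard one, and its inclusion into $P_s$ is a homotopy equivalence. Both partitions are thickenings, relative to $B$, of complexes of large codimension. The region between their frontiers is therefore an $h$-cobordism. Lemma 5.4 now applies. ∎

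**Corollary 5.6.** *All models of a smoothable fibration $Y$ have the same class, which we denote by $\Delta(Y)$.*

*Proof.* Let $M\to M'$ be a fiber homotopy equivalence over $X$. The homotopy pushout of $S\times X\leftarrow M\to M'$ is pure, with $g=0$. Lemmas 5.1 and 5.2 and Proposition 5.5 give $\Delta(M')-\Delta(M)=0$. ∎

By Lemma 5.2, the cofiber $Y/Y'$ of a map $Y'\to Y$ of smoothable retractive fibrations is smoothable, and
$$\Delta(Y/Y')=\Delta(Y)-\Delta(Y'),\qquad\Delta(\Sigma_XY)=-\Delta(Y).\tag{5.1}$$

## 6. Generators After Base Change

**Proposition 6.1.** *Let $S$ be a finite connected complex. Let $\mathcal E$ be a local system of connective $R$-modules on $S$, with $\pi_0\mathcal E_s$ finitely generated over $\pi_0R$. There exist a finite complex $S'$, a map $q:S'\to S$, a local system $\mathcal V$ of finitely generated free $R$-modules on $S'$, and a map $\mathcal V\to q^*\mathcal E$, such that:*

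1. *$q$ is surjective on real homology;*
2. *$\mathcal V\to q^*\mathcal E$ is surjective on $\pi_0$ in each fiber;*
3. *the map $S'\to BGL(R)^+$ defined by $\mathcal V$ is null-homotopic.*

*Proof.* Let $\mathcal A_g\to S$ be the fibration whose fiber $\mathcal A_{g,s}$ is the classifying space of pairs $(V,\phi)$, where $V\simeq R^g$ and $\phi:V\to\mathcal E_s$ is surjective on $\pi_0$. Direct sum gives fiberwise products $\mathcal A_g\times_S\mathcal A_{g'}\to\mathcal A_{g+g'}$. Adding $(R,0)$ gives fiberwise maps $\sigma:\mathcal A_g\to\mathcal A_{g+1}$. On the homology of a fiber, the product is associative and graded commutative, and $\sigma(ab)=\sigma(a)b$.

Let $u=(V,\phi)$ and $u'=(V',\phi')$ be points of $\mathcal A_{g,s}$. Since $V'$ is free, $\phi'$ factors through $\phi$. A shear of $V\oplus V'$ then carries $(\phi,\phi')$ to $(\phi,0)$, as in Schanuel's lemma. By symmetry,
$$\sigma^g[u]=[u][u']=\sigma^g[u']\qquad\text{in }H_0(\mathcal A_{2g,s}).\tag{6.1}$$

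Let $\mathcal C_g$ be the local system of chain complexes $s\mapsto C_*(\mathcal A_{g,s};\mathbb R)$. A *unit section* over a subcomplex of $S$ is a map of local systems $\mathbb R\to\mathcal C_g$ of augmentation $1$. We construct one over $S$ by induction on skeleta, allowing $g$ to grow.

For large $g$ the fibers are nonempty, so a unit section exists over the vertices. After applying $\sigma^g$, it extends over the edges by (6.1).

Suppose that $c$ is a unit section of $\mathcal C_g$ over the $j$-skeleton, with $j\ge1$. Trivialize over a $(j+1)$-cell. On its boundary, the class of $c$ is
$$1\otimes\epsilon+\theta\otimes o\ \in\ H^*(S^j)\otimes H_*(\mathcal A_{g,s}),$$
where $\theta$ generates $H^j(S^j)$. The section extends over the cell if and only if $o=0$. Since $\epsilon$ has augmentation $1$, (6.1) gives $\epsilon^2=\sigma^g\epsilon$.

We apply the classical polynomial for lifting idempotents and put
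$$c'=3\sigma^g(c^2)-2c^3.$$
This is a unit section of $\mathcal C_{3g}$ over the $j$-skeleton. Since $\theta^2=0$, its obstruction on each cell is
$$6(\sigma^g\epsilon-\epsilon^2)\,o=0.$$
So $c'$ extends over the $(j+1)$-skeleton, which completes the induction.

On taking homotopy colimits over $S$, a unit section splits $H_*(\mathcal A_g;\mathbb R)\to H_*(S;\mathbb R)$. Choose a finite complex $S_1\to\mathcal A_g$ whose homology surjects onto that of $S$. It carries a local system $\mathcal V_1$ with properties 1 and 2.

To obtain property 3, pull back the acyclic map $BGL(R)\to BGL(R)^+$ along $-[\mathcal V_1]:S_1\to BGL(R)^+$. The resulting space maps to $S_1$ by a homology isomorphism. Choose a finite complex $S'$ mapping to it whose homology still surjects onto that of $S$. Then $S'$ carries a free local system $\mathcal V_2$ such that $[\mathcal V_1\oplus\mathcal V_2]$ is null-homotopic. Put $\mathcal V=\mathcal V_1\oplus\mathcal V_2$, and map $\mathcal V_2$ to $q^*\mathcal E$ by zero. ∎

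## 7. Proof of Theorem 1.4

Put $\Gamma=\pi_1X$. We say that a retractive fibration $Y$ over a connected base has *length at most $\ell$* if:

* its fibers are connected, and $X\to Y_s$ is an isomorphism on $\pi_1$;
* for some $p\ge2$, the complex $C_*(Y_s,X;\mathbb Z\Gamma)$ is chain homotopy equivalent to a complex of finitely generated free modules in degrees $p,\dots,p+\ell$.

For any family $M$, the fibration $\Sigma_X^2(M\sqcup(S\times X))$ is smoothable and has finite length. By (5.1), its class is $\Delta(M)$. It therefore suffices to prove that $\Delta(Y)=0$ for every smoothable $Y$ of length at most $\ell$. We use induction on $\ell$, for all bases at once.

If $\ell=0$, the relative Hurewicz theorem shows that $\pi_p(Y_s,X)=\ker(\pi_pY_s\to\pi_pX)$ is free over $\mathbb Z\Gamma$. A basis gives an equivalence $X\vee\bigvee S^p\to Y_s$ of retractive spaces. So $Y$ is pure, and Proposition 5.5 applies.

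Let $\ell\ge1$. The local system $\mathcal E=\Sigma_X^{\infty-p}Y$ is connective, and $\pi_0\mathcal E_s=H_p(Y_s,X;\mathbb Z\Gamma)$ is finitely generated. Take $q:S'\to S$ and $\mathcal V\to q^*\mathcal E$ from Proposition 6.1, and work on each component of $S'$. Add a constant free summand to $\mathcal V$ if necessary, mapping it by zero. By Theorem 5.3(b), we then have $\mathcal V\simeq\Sigma_X^{\infty-p'}P$ for a family $P$ of partitions.

Since $S'$ is finite and the fibers of $P$ are compact, the stable map $\mathcal V\to q^*\mathcal E$ is represented by a map of retractive fibrations
$$\Sigma_X^aP\longrightarrow\Sigma_X^b\,q^*Y,\qquad p'+a=p+b=:d.$$
Its cofiber $Y'$ is smoothable. By (5.1) and Lemma 5.4,
$$\Delta(Y')=(-1)^b\,q^*\Delta(Y).$$

Because $\ell\ge1$, the relative chain complex of a fiber of $Y'$ is equivalent to a finitely generated free complex $C$ in degrees $d,\dots,d+\ell$. By construction $H_d(C)=0$, so $C_{d+1}\to C_d$ is split surjective with stably free kernel. Wedge $Y'$ with a constant family of $(d+1)$-spheres to make this kernel free. This does not change $\Delta(Y')$, and the result has length at most $\ell-1$.

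By induction, $q^*\Delta(Y)=0$. Since $q^*$ is injective, $\Delta(Y)=0$. The uniqueness of $x$ follows by evaluating on families whose fiber is a point. ∎

# Part III. Proof of the intermediate results and an application

## 8. Proof of Proposition 4.1

**Lemma 8.1.** *Let $M\to S$ have closed fibers, and let $\varpi:M'\to M$ have compact fibers. Pull back $(F,h^F)$ from $M$. Use a connection $\varpi^*\nabla\oplus\nabla'$ and a vector field $v$ tangent to the fibers of $\varpi$. Then $\mathcal T^{\rm top}(M'/S,F)$ is independent of $\nabla'$ and $v$. The same holds for such changes supported in $M'$ when $M'$ is part of a larger family.*

*Proof.* Join two choices over $S\times I$. By naturality and Stokes' formula, the torsion changes by the integral of $e_v\wedge h(F)$ over $I$ and the fibers. Here $e_v=\varpi^*e(TZ,\nabla)\wedge e'$, where the degree of $e'$ is the fiber dimension $\rho$ of $\varpi$. The integral of $e'$ over $I$ and the fibers of $\varpi$ is zero, because together they have dimension $\rho+1$. ∎

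**Lemma 8.2.** *For such data, and equal metrics on cohomology, $\mathcal T^{\rm top}(\mathbb D(\xi),F)=\mathcal T^{\rm top}(M,F)$.*

*Proof.* Taking disc bundles, with the contractible choice of a rounding of corners, defines a map
$$\mathbf C_n(X\times BO(\rho))\to\mathbf C_{n+\rho}(X).$$
It commutes with $\chi$ through the bundle projection. To compare the maps $t$, add the radial vector field of $\xi$ to $v$, and write the normal bundle of $M$ as the sum of $\xi$ and the normal bundle of $\mathbb D(\xi)$. The map (3.1) is then unchanged.

On linear disc bundles, these identifications agree with those used to define (3.3). By the uniqueness of (3.3), the index paths of $M$ and $\mathbb D(\xi)$ correspond. The paths (3.2) also agree, since both use the same map (3.1) and the same product of Thom forms. ∎

**Lemma 8.3.** *Formula (2.3) holds for $\mathcal T^{\rm top}$, for vector fields supported in the collars and normal to $N$.*

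*Proof.* Regard $A$ and $B$ as morphisms $\emptyset\to N$ and $N\to\emptyset$. The cylinder $N\times I$, with one end free, gives morphisms $c:\emptyset\to N$ and $c':N\to\emptyset$. In the path groupoid of the cobordism category we have $AB\simeq(Ac')(cc')^{-1}(cB)$. This is a path
$$[M]+[N\times I]\simeq[A]+[B].\tag{8.1}$$
Since (3.3) is defined on all of $\mathbf C_n(X)$, the four index paths intertwine the images of (8.1) under $t$ and $\chi$. We compute these two images.

By Lemma 8.1, we may use vector fields that are infinite along the cuts. Each of $A,B,c,c'$ then contributes its own map (3.1) and its own path (3.2). The image of (8.1) under $t$ only reorders these four summands, so it contributes the zero form.

The image under $\chi$ is given by the cofiber sequences of the pairs $(M,A)$ and $(B,N)$, which have the same fiberwise relative complex $E$. After applying $r$, this is the additivity path of the Mayer–Vietoris sequence
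$$C^\bullet(M)\to C^\bullet(A)\oplus C^\bullet(B)\to C^\bullet(N)$$
of fiberwise cochains. Indeed, the two pair sequences filter it, and the graded pieces are, up to sign, the identity maps of $E$, $C^\bullet(N)$ and $C^\bullet(A)$. By Lemma 2.1, this path contributes $\mathcal T_{\rm MV}$. ∎

*Proof of (4.1).* Apply Theorem 2.2(a) and Lemma 8.3 to $M$, $DA$ and $DB$. In the combination $2M-DA-DB$, the terms with boundary cancel. The remaining Mayer–Vietoris terms are the same for $\widetilde{\mathcal T}$ and $\mathcal T^{\rm top}$. The integral $\int_Ze(TZ)J(TZ)$ is local, so it also cancels in this combination. ∎

*Proof of (4.2).* Let $\rho$ be the rank of $\xi$. Since $\rho\ge\dim Z+2$, the fiberwise cohomology of $\mathbb S(\xi)\to S$ is
$$H^\bullet(Z,F)\oplus H^\bullet(Z,F\otimes o(\xi))[1-\rho],$$
and the two summands occupy different degrees. Fix metrics on the summands, and use the same ones for $\xi\oplus\mathbb R$. Theorem 2.2(b) and (c) give
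$$\widetilde{\mathcal T}(\mathbb S(\xi),F)=\widetilde{\mathcal T}(M,F)-(-1)^\rho\,\widetilde{\mathcal T}(M,F\otimes o(\xi))+(1+(-1)^\rho)\,m\,\mathrm{tr}^*J(\xi).$$
Adding the same formula for $\xi\oplus\mathbb R$, we get
$$\widetilde{\mathcal T}(\mathbb S(\xi))+\widetilde{\mathcal T}(\mathbb S(\xi\oplus\mathbb R))=2\widetilde{\mathcal T}(M)+2m\,\mathrm{tr}^*J(\xi).\tag{8.2}$$

Next, cut $\mathbb S(\xi\oplus\mathbb R)$ along $\mathbb S(\xi)$ into two copies of $\mathbb D(\xi)$. The Mayer–Vietoris sequence is a sum of isometries and of sequences
$$0\to H^i\xrightarrow{(1,1)}H^i\oplus H^i\xrightarrow{(1,-1)}H^i\to0.$$
Both maps here are $\sqrt2$ times flat partial isometries, and their contributions cancel. So $\mathcal T_{\rm MV}=0$, and Lemmas 8.1–8.3 give
$$\mathcal T^{\rm top}(\mathbb S(\xi))+\mathcal T^{\rm top}(\mathbb S(\xi\oplus\mathbb R))=2\mathcal T^{\rm top}(M).\tag{8.3}$$

Finally, the vertical tangent bundles of both sphere bundles over $S$ are stably $TZ\oplus\xi$, and the Euler characteristics of the two spheres add up to $2$. Their $J$ terms therefore add up to $2m\,\mathrm{tr}^*(J(TZ)+J(\xi))$. Subtracting this and (8.3) from (8.2) gives (4.2). ∎

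## 9. Proof of Proposition 4.2

This is the doubling argument of Igusa [Ig2]. Naturality is clear.

To prove condition 3, suppose first that $\xi$ has large rank. We have $\partial\mathbb D(\xi)=\mathbb S(\xi)\cup\mathbb D(\xi|_{\partial M})$, so (4.1) gives
$$2\delta(\partial\mathbb D(\xi))=\delta\big(\mathbb S(\xi|_{DM})\big)+\delta\big(\mathbb S(\xi|_{\partial M}\oplus\mathbb R)\big).$$
The double of $\mathbb D(\xi)$ is $\partial\mathbb D(\xi\oplus\mathbb R)$. Add the displayed formulas for $\xi$ and $\xi\oplus\mathbb R$, and apply (4.2) over $DM$ and over $\partial M$. The result is
$$4\Delta(\mathbb D(\xi))=2\delta(DM)+2\delta(\partial M)=4\Delta(M).$$
For arbitrary $\xi$ and large $L$, it follows that
$$\Delta(\mathbb D(\xi))=\Delta(\mathbb D(\xi)\times I^L)=\Delta(\mathbb D(\xi\oplus\mathbb R^L))=\Delta(M).$$

To prove condition 2, write $\partial M_i=N\cup P_i$, so that $\partial M=P_1\cup P_2$. Applying (4.1) to these three decompositions gives
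$$\delta(\partial M_1)+\delta(\partial M_2)-\delta(\partial M)=\delta(DN)=\delta(\partial(N\times I)).$$
The same identity for $M\times I$ reads
$$\delta(DM_1)+\delta(DM_2)-\delta(DM)=\delta(D(N\times I)).$$
Half the sum of the two identities is $\Delta(M_1)+\Delta(M_2)-\Delta(M)=\Delta(N\times I)$, which equals $\Delta(N)$ by condition 3. ∎

## 10. The Transfer Index Conjecture

### 10.1. The defect

In the language of §2.1, the constructions of [BGe] read as follows. A class in $\widehat{K\mathcal O}{}^0(S)$ is represented by a map $S\to\Omega^\infty K(\mathcal O)$, a closed form, and a path between the regulator of the map and the form. The regulator is taken at all complex embeddings. The map $a$ changes the path, and its kernel is $r(K\mathcal O^{-1}(S))$.

The cycle map is given by the paths of §2.1, and the differential transfer by (3.2). The topological index is the transfer of the cycle of $\mathcal V$. The analytic index is
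$$\sum_i(-1)^i\,\mathrm{cycl}(R^i\pi_*\mathcal V)+a(\widetilde{\mathcal T}).$$

The index path (3.4) exists already in $K(\mathcal O)$. Definition 3.2 therefore says that the topological index is the same sum with $a(\mathcal T^{\rm top})$ in place of $a(\widetilde{\mathcal T})$. Theorem 1.1 now gives the formula of Theorem 1.5. For odd-dimensional fibers the Euler form is zero, so the defect vanishes.

Let $\xi$ be a complex vector bundle over a compact manifold $B$. Multiplication by $i$ gives a nowhere zero vertical vector field on $\mathbb S(\xi)$, and scaling it to infinity gives a null-homotopy of the transfer. The integral cohomology sheaves are constant, of ranks one in an even and an odd degree. This gives a null-homotopy of the class of the fiberwise cochains in $K(\mathbb Z)$.

The index path thus closes up to a loop $y(\xi)\in K\mathbb Z^{-1}(B)$. By Definition 3.2, Theorem 1.1 and Theorem 2.2(b),
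$$r(y(\xi))=\mathcal T^{\rm top}(\mathbb S(\xi),\mathbb C)=2J(\xi_{\mathbb R}).\tag{10.1}$$
For circle bundles, the existence of classes of this kind was predicted in [BGe, Conjecture 5.21]. Taking $\xi=TZ\otimes\mathbb C$ gives
$$4\,\mathrm{tr}^*J(TZ)=r\big(\mathrm{tr}^*y(TZ\otimes\mathbb C)\big).$$
Hence the defect is killed by $4$.

### 10.2. A counterexample

We use the following known facts.

* The group $K_3(\mathbb Z)\cong\mathbb Z/48$ surjects onto $K_3(\mathbb F_3)\cong\mathbb Z/8$, and $K_5(\mathbb Z)\cong\mathbb Z$ [We, Chapter VI]. The regulator is injective on $K_5(\mathbb Z)$ [Bo].
* The space $BGL(\mathbb F_3)^+$ is the fiber of $\psi^3-1:BU\to BU$. In particular, $\pi_5U$ surjects onto $K_5(\mathbb F_3)\cong\mathbb Z/26$ [Qu].
* Let $\Phi$ be the fiber of $\mathbf A(*)\to K(\mathbb Z)$. Oriented spherical fibrations induce an isomorphism $\mathbb Z/2=\pi_2BSG\to\pi_2\Phi$ [Wa1, §3], [BW].

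Let $L$ be the Hopf line bundle on $\mathbb{CP}^2$. Regard the reduced part of $y(L)$ as a map $y:\Sigma\mathbb{CP}^2\to BGL(\mathbb Z)^+$, and let $\lambda\in K_3(\mathbb Z)$ be its restriction to $\Sigma\mathbb{CP}^1$.

The index path and the null-homotopy of the transfer both exist in $\mathbf A(*)$. So the boundary of $\lambda$ in $\pi_2\Phi$ is the reduced class of $\chi(\mathbb S(L))=1-[S^L]$, with its homological trivialization. The spherical fibration $S^L$ over $\mathbb{CP}^1$ is stably nontrivial, because $w_2(L)\ne0$. This boundary is therefore nonzero, and $\lambda$ is not divisible by $2$. It follows that $\lambda$ maps to a generator of $K_3(\mathbb F_3)$.

Put $S=S^2\times S^2$. Let $\varphi:S\to\mathbb{CP}^2$ classify the line bundle $L'$ of bidegree $(1,1)$, so that $\int_Sc_1(L')^2=2$. The top cell of $\Sigma S$ splits off, which gives a degree one map $s:S^5\to\Sigma S$. Put
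$$x=y\circ\Sigma\varphi\circ s\in K_5(\mathbb Z).$$

**Lemma 10.1.** *The element $x$ is not divisible by $2$.*

*Proof.* Since $\widetilde K^0(\Sigma\mathbb{CP}^2)=0$, the image of $y$ in $BGL(\mathbb F_3)^+$ lifts to $U$. The lift is a class
$$w=\alpha(L-1)+\beta(L-1)^2\in\widetilde K^0(\mathbb{CP}^2),\qquad\alpha,\beta\in\mathbb Z.$$
The integer $\alpha$ is odd, because $\lambda$ maps to a generator of $\mathbb Z/8$. The composite of the lift with $\Sigma\varphi\circ s$ is, up to sign,
$$\int_S\mathrm{ch}(\varphi^*w)=\alpha+2\beta\ \in\ \pi_5U=\mathbb Z.$$
So $x$ maps to an odd element of $\mathbb Z/26$. ∎

Let $M=\mathbb P(L'_{\mathbb R}\oplus\mathbb R)\to S$, which has fiber $\mathbb{RP}^2$. On the fiberwise double cover, $TZ$ is stably the pullback of $L'_{\mathbb R}$. Hence $J(TZ)=\pi^*J(L'_{\mathbb R})$. The fiber has Euler characteristic $1$, so (10.1) gives
$$\mathrm{tr}^*J(TZ)=J(L'_{\mathbb R})=\tfrac12\,r(\varphi^*y).$$

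Suppose that this class equals $r(y')$ for some $y'\in K\mathbb Z^{-1}(S)$. Restricting along $s$ gives $r(x)=2r(x')$ with $x'\in K_5(\mathbb Z)$. Then $x=2x'$, which contradicts Lemma 10.1. The defect is therefore nonzero for $\mathcal V=\mathbb Z$, and the proof of Theorem 1.5 is complete. ∎

## References

[BDKW] B. Badzioch, W. Dorabiała, J. Klein, B. Williams, *Equivalence of higher torsion invariants*, Adv. Math. 226 (2011).

[BS] J. Becker, R. Schultz, *Axioms for bundle transfers and traces*, Math. Z. 227 (1998).

[BGo] J.-M. Bismut, S. Goette, *Families torsion and Morse functions*, Astérisque 275 (2001).

[BL] J.-M. Bismut, J. Lott, *Flat vector bundles, direct images and higher real analytic torsion*, J. Amer. Math. Soc. 8 (1995).

[BZ] J.-M. Bismut, W. Zhang, *An extension of a theorem by Cheeger and Müller*, Astérisque 205 (1992).

[BW] M. Bökstedt, F. Waldhausen, *The map $BSG\to A(*)\to QS^0$*, Ann. of Math. Stud. 113 (1987).

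[Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. École Norm. Sup. 7 (1974).

[Bu] U. Bunke, *Equivariant higher analytic torsion and equivariant Euler characteristic*, Amer. J. Math. 122 (2000).

[BGe] U. Bunke, D. Gepner, *Differential function spectra, the differential Becker–Gottlieb transfer, and applications to differential algebraic K-theory*, Mem. Amer. Math. Soc. 269 (2021); arXiv:1306.0247.

[Ch] J. Cheeger, *Analytic torsion and the heat equation*, Ann. of Math. 109 (1979).

[DWW] W. Dwyer, M. Weiss, B. Williams, *A parametrized index theorem for the algebraic K-theory Euler class*, Acta Math. 190 (2003).

[Ge] J. Genauer, *Cobordism categories of manifolds with corners*, Trans. Amer. Math. Soc. 364 (2012).

[Go1] S. Goette, *Morse theory and higher torsion invariants I, II*, arXiv:math/0111222, math/0305287.

[Go2] S. Goette, *Torsion invariants for families*, Astérisque 328 (2009); arXiv:0804.3020.

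[Ig1] K. Igusa, *Higher Franz–Reidemeister torsion*, AMS/IP Stud. Adv. Math. 31 (2002).

[Ig2] K. Igusa, *Axioms for higher torsion invariants of smooth bundles*, J. Topol. 1 (2008).

[Ma] X. Ma, *Functoriality of real analytic torsion forms*, Israel J. Math. 131 (2002).

[Mi] R. Mickler, *A Cheeger–Müller theorem for flat superconnections*, arXiv:2611.11773.

[Mü] W. Müller, *Analytic torsion and R-torsion of Riemannian manifolds*, Adv. Math. 28 (1978).

[Oh1] C. Ohrt, *Axioms for higher twisted torsion invariants of smooth bundles*, arXiv:1211.4058.

[Oh2] C. Ohrt, *Comparison of higher smooth torsion*, arXiv:1901.02481.

[PY] M. Puchol, J. Yan, *Generalized Morse functions, excision and higher torsions*, arXiv:2407.17100.

[PZZ1] M. Puchol, Y. Zhang, J. Zhu, *Adiabatic limit, Witten deformation and analytic torsion forms*, arXiv:2009.13925.

[PZZ2] M. Puchol, Y. Zhang, J. Zhu, *A comparison between the Bismut–Lott torsion and the Igusa–Klein torsion*, arXiv:2105.11985.

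[Qu] D. Quillen, *On the cohomology and K-theory of the general linear groups over a finite field*, Ann. of Math. 96 (1972).

[RS] G. Raptis, W. Steimle, *Parametrized cobordism categories and the Dwyer–Weiss–Williams index theorem*, J. Topol. 10 (2017); arXiv:1606.07925.

[Wa1] F. Waldhausen, *Algebraic K-theory of spaces, a manifold approach*, CMS Conf. Proc. 2, Part 1 (1982).

[Wa2] F. Waldhausen, *Algebraic K-theory of spaces*, Lecture Notes in Math. 1126 (1985).

[Wa3] F. Waldhausen, *Algebraic K-theory of spaces, concordance, and stable homotopy theory*, Ann. of Math. Stud. 113 (1987).

[WJR] F. Waldhausen, B. Jahren, J. Rognes, *Spaces of PL manifolds and categories of simple maps*, Ann. of Math. Stud. 186 (2013).

[We] C. Weibel, *The K-book*, Grad. Stud. Math. 145 (2013).

[Ya] J. Yan, *A new proof of gluing formula for analytic torsion forms*.
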